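\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\calA{\mathcal{A}}
\newcommand\calB{\mathcal{B}}
\newcommand\calE{\mathcal{E}}
\newcommand\calR{\mathcal{R}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Id{\mathrm{Id}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Div{\operatorname{div}}
\newcommand\psirel{\psi^{\mathrm{rel}}}
\newcommand\eps{\varepsilon}
\newcommand\Hcr{$H_{\mathrm{Cryst}}$}
\newcommand\Hri{$H_{\mathrm{Rigid}}$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE Dislocations as ground states of particle systems\\[1mm]
and application to pair potentials}\\[5mm]
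Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.8\textwidth}
We consider frame-indifferent particle systems of finite range whose states of zero energy are the copies of a Bravais lattice. Neither a reference configuration nor a set of bonds is prescribed. We prove that edge dislocations in the plane, and periodic straight dislocations in three dimensions, exist as ground states if the Burgers vector obeys Frank's rule strictly, and do not if it violates the rule. Conversely, a nonempty ground state with logarithmic energy growth is a perfect crystal or a single dislocation with a bounded core. The results apply to pair potentials on the triangular and the face-centered cubic lattice.
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

The theory of crystal plasticity rests on the premise that a lattice can host topological defects of atomic width. Far from such a dislocation the atoms follow an explicit singular solution of linear elasticity. Close to it they form a core, whose structure is decided by the interatomic forces. Simulations compute cores by minimizing an atomistic energy, and the mathematical theory of these computations takes the existence of a solution as a hypothesis \cite{EOS,BHO}. Hudson and Ortner \cite{HO14} proved existence for a screw dislocation in a scalar model, in which atoms move only along the line. To our knowledge the problem has remained open for vectorial models, and in particular for edge dislocations. We solve it here for finite-range energies with a nondegenerate crystalline ground state, in the sense of Section~\ref{secass}.

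The energies have the form
\begin{equation}\label{eqintro}
 E(X;U)=\sum_{x\in X\cap U}E_x(X),
\end{equation}
where $X$ is a set of atoms in $\R^2$, or a set of atoms in $\R^3$ which is periodic in one direction, and the site energy $E_x\ge0$ depends on the atoms near $x$. A ground state is a configuration whose energy cannot be lowered by moving, adding or deleting atoms in a bounded part of the cross section. For a configuration with Burgers vector $b$ the energy in a cylinder $T_R$ of radius $R$ diverges, and the quantity to be minimized is
\begin{equation}
 \calE(X)=\lim_{R\to\infty}\big(E(X;T_R)-\psi(b)\log R\big),
\end{equation}
where $\psi(b)$ is the line tension of linear elasticity. This functional is neither convex nor coercive. Bonds can break and form again, dipoles, voids and small grains can nucleate, and the dislocation can split into several others. It is not even evident that $\calE$ is bounded from below.

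We show that the outcome is decided by Frank's rule \cite{HB}. If
\begin{equation}\label{eqfrankintro}
 \psi(b)<\psi(b_1)+\dots+\psi(b_N)
\end{equation}
for every splitting of $b$ into $N\ge2$ nonzero lattice vectors, then $\calE$ has a minimizer, which is a ground state. If the opposite strict inequality holds for some splitting, then $\inf\calE=-\infty$. We also prove that perfect crystals and single dislocations are the only nonempty ground states with logarithmic energy growth.

The starting point is the treatment of the cell problem by Conti, Garroni and Marziani \cite[Sections~3.1 and~4]{CGM}. They describe the crystal in the deformed configuration, by a field $\beta$ whose circulations are lattice vectors. In a hollow cylinder they combine a rigidity estimate which is uniform in the inner radius with the selection of a good scale, at which the energy is linearized. The coefficient of the logarithm is then $\psi(b)$, whatever the model does in the core. We turn this insensitivity to the core into a regularity argument. If a minimizer has a good annulus of radius $r$, its energy inside is known to leading order. This forces the defects into a few clusters, each surrounded by a good annulus of radius at most $\sqrt r$. Repeating the step, one reaches a radius which does not depend on $r$.

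Section~\ref{seclin} recalls the linear theory, and Section~\ref{secmain} contains the model, the results and the examples. In Section~\ref{seccyl} we construct lattice coordinates and prove the lower bound in a hollow cylinder, and in Section~\ref{secub} we construct competitors. The descent through the scales is carried out in Section~\ref{seccomp}. The main results are proven in Section~\ref{secproofs}.

For scalar lattice models, the existence result of \cite{HO14} was extended to several dislocations in \cite{HO15}, and core energies and metastable states were obtained in \cite{ADGP}. For vectorial models the known asymptotic results concern the leading logarithmic term. We refer to \cite{GLP,DGP} for planar continuum theories, to \cite{ADLPP,ADPP} for planar lattice models, and to \cite{CGO15,CGM,CGO24} for three dimensions. At this order, a bounded core cannot be distinguished from a cloud of $o(\log R)$ defects. Energies without a reference lattice were studied in \cite{LM}, and more recently in \cite{KZ} for rigid polycrystals. Our local labelling of the atoms, and our examples, follow the literature on crystallization \cite{Radin,Theil,FT}. The clearing-out lemma is modelled on Ginzburg--Landau theory \cite{BBH}, and the classification is a counterpart of the results of \cite{BMR,Shafrir,Sandier} on entire vortex solutions.

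We do not treat the case of equality in \eqref{eqfrankintro}, potentials of infinite range such as Lennard-Jones, or nonperiodic perturbations of a line in $\R^3$. We also do not claim that minimizers are unique or nondegenerate.

\section{Straight dislocations in linear elasticity}\label{seclin}

In the whole paper $d\in\{2,3\}$ and $x':=(x_1,x_2)$. If $d=3$ we fix a period $\tau=Le_3$ with $L>0$. Sums and integrals over $\tau$-periodic sets extend over one period. If $d=2$, all conditions which involve $\tau$ or $e_3$ are to be dropped. We identify a subset of $\R^2$ with the set of those $x\in\R^d$ for which $x'$ lies in it. For $z\in\R^2$ we define the full and hollow cylinders
\[
 T_r(z):=\{x:|x'-z|<r\},\qquad T_{r,R}(z):=\{x:r<|x'-z|<R\},
\]
and omit $z$ if it is zero. We abbreviate
\[
 A_s:=T_{s,4s},\qquad A_s':=T_{2s/3,6s},\qquad A_s^+:=T_{s/2,8s}.
\]
We fix a smooth function $\vartheta:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and set $\vartheta_s(x):=\vartheta(|x'|/s)$.

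\subsection{The strain field and its energy}

Let $\C$ be a symmetric tensor which vanishes on skew-symmetric matrices and obeys $\C F\cdot F\ge c|F+F^T|^2$. The following is classical; see \cite{GLP} for $d=2$, and \cite[Lemma~5.1]{CGO15} and \cite[Lemmas~2.3 and~2.4]{CGM} for $d=3$.

\begin{lemma}
For every $b\in\R^d$ there is a unique field $\xi_b\in C^\infty(\{x'\ne0\};\R^{d\times d})$ which is positively $(-1)$-homogeneous, independent of $x_3$, curl free, has circulation $b$ around the axis $\{x'=0\}$, and obeys $\xi_be_3=0$ and $\Div\C\xi_b=0$ distributionally in $\R^d$. It depends linearly on $b$, and there is a positive definite quadratic form $\psi$ such that
\begin{equation}\label{eqpsi}
 \int_{T_{r,R}}\tfrac12\C\xi_b\cdot\xi_b\,dx=\psi(b)\log\frac Rr .
\end{equation}
\end{lemma}

We write $\xi_b=Du_b$, where $u_b$ is multivalued, with branches that differ by multiples of $b$. By homogeneity, \eqref{eqpsi} also holds with the weight $\vartheta_R-\vartheta_r$ in place of the characteristic function of $T_{r,R}$.

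\begin{lemma}\label{lemlinear}
If $r\ge1$, $R\ge2r$, and $w$ is single-valued, $\tau$-periodic and Lipschitz in $T_{r,2R}$, then
\[
 \Big|\int(\vartheta_R-\vartheta_r)\,\C\xi_b\cdot Dw\,dx\Big|\le C|b|\big(\|Dw\|_{L^2(T_{r,2r})}+\|Dw\|_{L^2(T_{R,2R})}\big).
\]
\end{lemma}
\begin{proof}
Integration by parts leaves the two terms $\int(\C\xi_bD\vartheta_s)\cdot w\,dx$, $s\in\{r,R\}$. They vanish for constant $w$, since $\Div\C\xi_b=0$ across the axis. We conclude with Poincar\'e's inequality in $T_{s,2s}$.
\end{proof}

\subsection{Frank's rule}

Let $\calB\subset\R^d$ be a Bravais lattice. A \emph{splitting} of $b\in\calB$ is a representation $b=b_1+\dots+b_N$ with $b_i\in\calB\setminus\{0\}$; for $b=0$ we allow $N=0$. As in \cite{GLP} we set
\[
 \psirel(b):=\min\Big\{\sum_i\psi(b_i): b=b_1+\dots+b_N \text{ is a splitting}\Big\},
\]
and call a splitting \emph{optimal} if it attains the minimum. Only finitely many splittings of $b$ have $\sum_i\psi(b_i)$ below a given bound.

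\begin{definition}
A vector $b\in\calB\setminus\{0\}$ is \emph{stable} if $\psi(b)=\psirel(b)$. It is \emph{strictly stable} if its only optimal splitting is the one with $N=1$.
\end{definition}

A nonzero vector which is not strictly stable is a sum of vectors with smaller $\psi$. Therefore the strictly stable vectors generate $\calB$.

\section{Model and main results}\label{secmain}

\subsection{Particle systems}

We fix a Bravais lattice $\calB$ with $\tau\in\calB$, denote by $v$ the volume of its unit cell, and fix $\delta>0$ smaller than the length of every nonzero lattice vector. A \emph{configuration} is a set $X\subset\R^d$ whose points, the atoms, have mutual distances at least $\delta$. Configurations form a compact set with respect to local Hausdorff convergence. A \emph{perfect crystal} is the image of $\calB$ under a rigid motion; all rigid motions preserve orientation.

The site energy of $x\in X$ is $E_x(X):=E_0(X-x)$. We assume that $E_0$ is nonnegative, bounded and lower semicontinuous, that $E_0(QX)=E_0(X)$ for all $Q\in\SO(d)$, and that $E_0(X)$ depends only on $X\cap B_{R_0}$. The radius $R_0$ is chosen so that $\calB\cap\partial B_{R_0}=\emptyset$. We define $E(X;U)$ by \eqref{eqintro}.

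Let $\calR:=\calB\cap B_{R_0}\setminus\{0\}$, and let $\iota\in(\R^d)^\calR$ be given by $\iota_\rho:=\rho$. Matrices act on $(\R^d)^\calR$ componentwise. For $g$ close to $\SO(d)\iota$ we set
\[
 V(g):=E_0\big(\{0\}\cup\{g_\rho:\rho\in\calR\}\big).
\]

\subsection{Main assumptions}\label{secass}

\paragraph{Assumption \Hcr:} All site energies of a nonempty configuration vanish if and only if it is a perfect crystal.

\paragraph{Assumption \Hri:} The function $V$ is $C^3$ near $\SO(d)\iota$. For every $a>0$ there are $a',\eta,C>0$ such that every $y:\calB\to\R^d$ with $|y(\ell)-\ell|\le\eta$ for $|\ell|\le a'+R_0$ obeys
\[
 \min_{A\text{ rigid}}\ \max_{|\ell|\le a}|y(\ell)-A\ell|^2\le C\sum_{|\ell|\le a'}V\big((y(\ell+\rho)-y(\ell))_{\rho\in\calR}\big).
\]

\paragraph{Remark.} Since $V\ge0=V(\iota)$, we have $DV(\iota)=0$ and $H:=D^2V(\iota)\ge0$. The Cauchy--Born tensor
\begin{equation}\label{eqC}
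 \C F\cdot F':=\frac1vH[F\iota,F'\iota]
\end{equation}
vanishes on skew-symmetric matrices by frame indifference. It is coercive on symmetric ones, by \Hri\ applied to affine maps. From now on $\xi_b$ and $\psi$ refer to this tensor.

\medskip
Both assumptions are in force in the rest of the paper. They concern arbitrary configurations. In everything that follows, except for their verification in Section~\ref{secpair}, configurations in $\R^3$ are $\tau$-periodic.

\subsection{Existence and classification of ground states}

\begin{definition}
Let $\kappa\ge1$. A configuration $X$ is \emph{$\kappa$-minimal} in $U$ if
\[
 E(X;T_s(z))\le\kappa E(X';T_s(z))
\]
whenever $T_s(z)\subset U$ and the configuration $X'$ agrees with $X$ outside $T_{s-R_0}(z)$. A \emph{ground state} is a configuration which is $1$-minimal in $\R^d$.
\end{definition}

\begin{definition}
For $b\in\calB$ we denote by $\calA_b$ the set of configurations which, after a rotation about the axis, agree outside some $T_R$ with
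\begin{equation}\label{eqAb}
 \{x:x+u_b(x)+w(x)\in\calB\},
\end{equation}
where $w:\R^d\to\R^d$ is Lipschitz and $\tau$-periodic, and $x\mapsto\|Dw\|_{L^\infty(B_1(x))}$ is square integrable.
\end{definition}

The set \eqref{eqAb} does not depend on the branch of $u_b$. The class $\calA_b$ is the spatial version of the class used in \cite{HO14,EOS}: the elastic solution plus a corrector of finite energy. For large $r_0$ it contains
\begin{equation}\label{eqXb}
 X_b:=\{x\notin T_{r_0}:x+u_b(x)\in\calB\}.
\end{equation}

\begin{proposition}\label{propren}
For every $X\in\calA_b$ the limit
\[
 \calE(X):=\lim_{R\to\infty}\big(E(X;T_R)-\psi(b)\log R\big)
\]
exists in $\R$. Further, $X$ is a ground state if and only if it minimizes $\calE$ in $\calA_b$.
\end{proposition}

Our main result is the following.

\begin{theorem}\label{thmexist}
Let $b\in\calB\setminus\{0\}$.
\begin{enumerate}
\item[(i)] If $b$ is strictly stable, then $\calE$ attains its minimum in $\calA_b$. In particular, $\calA_b$ contains a ground state.
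\item[(ii)] If $b$ is not stable, then $\inf_{\calA_b}\calE=-\infty$, and $\calA_b$ contains no ground state.
\end{enumerate}
\end{theorem}

Hence every model in our class has ground states with $d$ linearly independent Burgers vectors. The next statement shows that the asymptotic behaviour \eqref{eqAb} is a consequence of minimality.

\begin{theorem}\label{thmclass}
Let $X$ be a nonempty ground state with
\[
 \liminf_{R\to\infty}\frac{E(X;T_R)}{\log R}<\infty .
\]
Then either $X$ is a perfect crystal, or $X\in\calA_b$ for some stable $b$. For $d=3$ one may first have to replace $\calB$ by a rotated copy which contains $\tau$.
\end{theorem}

Both theorems rest on a regularity property of minimizers. We state it separately, as it applies to boundary value problems as well. The energy bound alone would only give $K\eps^{-1}\log R$ in place of $C$.

\begin{theorem}\label{thmreg}
For all $K,\eps>0$ there is $C$ with the following property. If $R\ge2$, $X$ is $1$-minimal in $T_R$ and $E(X;T_R)\le K\log R$, then at most $C$ atoms (per period) in $T_{R/2}$ have site energy larger than $\eps$.
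\end{theorem}

\subsection{Application to pair potentials}\label{secpair}

Let $k_2=6$ and $k_3=12$ be the kissing numbers, and let $\delta=1-\alpha$. By compactness, if $\alpha\in(0,\frac1{20})$ is small enough, no atom of a configuration has more than $k_d$ others within distance $1+\alpha$. Let $\phi_1$ be smooth on $[1-\alpha,\infty)$ and vanish on $[1+\alpha,\infty)$. Assume that $\phi_1\ge-1$, with equality only at $1$, and that $\phi_1''(1)>0$. Let $\phi_2$ be smooth, with values in $[-1,0]$ and support in $(\sqrt3-\alpha,\sqrt3+\alpha)$, and equal to $-1$ only at $\sqrt3$. We consider
\begin{equation}\label{eqpair}
 \sum_{x\in X}\Big(\mu+\frac12\sum_{y\in X\setminus\{x\}}\phi(|x-y|)\Big).
\end{equation}

\begin{proposition}
In the following two cases \eqref{eqpair} is a sum of site energies which obey all our assumptions:
\begin{enumerate}
\item[(i)] $d=2$, $\phi=\phi_1$, $\mu=3$, and $\calB$ is the triangular lattice of spacing $1$;
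\item[(ii)] $d=3$, $\phi=\phi_1+\eps\phi_2$ with $\eps>0$ small, $\mu=6+12\eps$, and $\calB$ is the face-centered cubic lattice of spacing $1$.
\end{enumerate}
\end{proposition}
\begin{proof}
The function $E^1_x:=\frac12(k_d+\sum_y\phi_1(|x-y|))$ is continuous and nonnegative. It vanishes exactly when $x$ has $k_d$ neighbours at distance $1$, and then there is no other atom within distance $1+\alpha$. Near the lattice it controls the squared strains of these bonds. Triangles, tetrahedra and octahedra are infinitesimally rigid, and adjacent cells of the lattice share a facet. This gives \Hri\ for $E^1$. If $d=2$ and $E^1$ vanishes identically, then the neighbours of each atom form a regular hexagon. Thus $X$, if nonempty, contains a triangular lattice, and there is no room for further atoms. This proves (i).

For (ii) we use Hales' theorem \cite{Hales}: a packing of congruent balls in $\R^3$, each of which touches twelve others, is a stack of hexagonal layers. In such a stack the only distance in $[\sqrt3-\alpha,\sqrt3+\alpha]$ is $\sqrt3$. It is attained by $6$ atoms in the layer of $x$, by $6$ in each adjacent layer, and by $3$ in each second layer, unless that layer lies directly over the one of $x$, in which case by none. The total is at most $24$, and it equals $24$ for all $x$ only in the face-centered cubic stack. By compactness there are $R,c>0$ such that
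\[
 \sum_{y\in X\cap B_R(x)}E^1_y\le c\quad\text{implies}\quad E^2_x:=12+\frac12\sum_y\phi_2(|x-y|)\ge0 .
\]
Let $f\ge0$ be smooth, with compact support and $f=1$ on $[0,R]$. We set
\[
 E_x:=E^1_x+\eps_1\sum_{y}f(|x-y|)(E^1_y-E^1_x)+\eps E^2_x .
\]
The middle term is antisymmetric in $x$ and $y$, so it does not change the total energy. For small $\eps_1>0$ the first two terms add up to at least $\eps_1\sum_{y\in X\cap B_R(x)}E^1_y$. Since $E^2$ is bounded, for small $\eps$ we have either $E_x>0$, or $E_x\ge\eps_1E_x^1+\eps E^2_x$ with $E_x^2\ge0$. The second alternative holds near the lattice. Both assumptions follow.
\end{proof}

In case (i) the symmetry of the lattice implies $\psi(b)=c|b|^2$. Every $b$ can be written as $ma_1+na_2$ with $m,n\ge0$, where $a_1,a_2$ are unit lattice vectors at an angle $\pi/3$. If $m+n\ge2$, then $|b|^2=m^2+mn+n^2>m+n$. Hence the six unit vectors are strictly stable and no other vector is stable, so that Theorem~\ref{thmexist} decides existence for every $b$. In both cases, if $\phi_1(1-\alpha)$ is large, no two atoms of a ground state have distance $\delta$, as deleting one of them would lower the energy. The constraint is then inactive, and the force on every atom vanishes.

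\section{Dislocated crystals in a cylinder}\label{seccyl}

We fix a radius $R_*$ which is large compared with $R_0$, $L$ and the diameter of a unit cell, and write
\[
 [f](x):=\|f\|_{L^\infty(B_{R_*}(x))}.
\]
Since atoms are $\delta$-separated, sums over atoms are bounded by integrals of such maximal functions. Replacing $R_*$ by another fixed radius changes these integrals at most by a constant factor, provided that the domain is enlarged by a bounded amount. For large $s$ the inclusions $A_s\subset A_s'\subset A_s^+$ leave room for this.

\subsection{Lattice coordinates and rigidity}

Let $G$ be the group of rigid motions which map $\calB$ onto itself. Their linear parts form the finite point group.

\begin{definition}
A \emph{chart} for $X$ in an open set $U$ is a multivalued locally Lipschitz map $\chi:U\to\R^d$ whose branches differ by elements of $G$, such that $X\cap U=\chi^{-1}(\calB)$, and such that on each ball of radius $R_*$ in $U$ the field $\beta:=D\chi$ is $\eta_0$-close to a constant rotation.
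\end{definition}

Here $\eta_0>0$ is a fixed small constant. It is chosen so that the points of $\chi^{-1}(\calB)$ have mutual distances larger than $\delta$, and so that the other atoms in $B_{R_0}(x)$, for $x\in X$ away from $\partial U$, are the points $x_\rho$ defined by $\chi(x_\rho)=\chi(x)+\rho$, $\rho\in\calR$. Further, $g(x):=(x_\rho-x)_\rho$ should lie well inside the region where $V$ is $C^3$. Then
\begin{equation}\label{eqsite}
 E_x=V(g(x)),\qquad |g(x)-\iota|\le C[\beta-\Id](x),\qquad E_x\le C[\beta-\Id]^2(x).
\end{equation}
The preimages of the Voronoi cells of $\calB$ tile $U$, and $\det\beta$ has integral $v$ over each of them. Therefore
\begin{equation}\label{eqriemann}
 \Big|\sum_{x\in X}f(x)-\frac1v\int f\,dx\Big|\le C\int\big([Df]+|f|\,|\beta-\Id|\big)dx
\end{equation}
for Lipschitz functions $f$ supported away from $\partial U$.

\begin{lemma}\label{lemchart}
There are $R_1,R_2,c_1,\eta_1,C>0$ such that the following holds, and $c_1$ can be taken arbitrarily small. Define the \emph{defect set}
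\[
 D(X):=\{z\in\R^2:E(X;T_{R_2}(z))>c_1\},
\]
and let $U\subset\R^2\setminus D(X)$ be open and connected. Then either $U$ contains no atom, or $X$ has a chart $\chi$ in $U$ with these properties. If $d=3$, then $\chi(x+\tau)=\chi(x)+t$ for some $t\in\calB$ with $|t|=L$. For almost every $z$ away from $\partial U$,
\begin{align}
 \dist^2(F\beta(z)^{-1},\SO(d))&\le C\sum_{x\in X\cap B_{R_1}(z)}V(Fg(x))&&\text{if }|F-\Id|\le\eta_1,\label{eqlocalrig}\\
 [\beta-F]^2(z)&\le C\int_{B_{2R_*}(z)}|\beta-F|^2dx&&\text{if }\dist(F,\SO(d))\le\tfrac12.\label{eqinverse}
\end{align}
\end{lemma}
In the second case we say that $X$ is \emph{ordered} in $U$. Unless another chart is specified, $\chi$ is the one constructed here.

\begin{proof}
We fix first $R_1\gg R_*$ and then a small $\eta>0$. For suitable $R_2$ and $c_1$ the following holds: if $z\notin D(X)$ and $B_{R_1}(z)$ contains an atom, then there is a rigid motion $A$ such that, in $B_{3R_1}(z)$, every point of $X$ is $\eta$-close to $A\calB$ and conversely. Indeed, a sequence of counterexamples with $z=0$, $R_2\to\infty$ and $c_1\to0$ would have a nonempty limit with vanishing site energies. By \Hcr\ this limit is a perfect crystal, a contradiction. It follows that the set of $z\in U$ for which $B_{R_1}(z)$ contains an atom is open and closed in $U$.

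Assume that this set is all of $U$. Near $z$ we label the atoms, letting $y(\ell)$ be the atom next to $A\ell$. For two points at distance at most $R_1$, the change of labels is $2\eta$-close to a rigid motion on a ball of radius $R_1$. As $\calB$ is discrete, it preserves relations of the form $\ell_1+\ell_4=\ell_2+\ell_3$. Hence it is affine and, again by discreteness, it belongs to $G$. Applied to the points $z$ and $z+\tau$, with the motions $A$ and $A+\tau$, this gives $y(\ell)+\tau=y(\ell+t)$ with $|t|=L$.

Let $\zeta$ be the average over the point group of the multilinear nodal function associated with a basis of $\calB$. The interpolation $\bar y:=\sum_\ell y(\ell)\zeta(\cdot-\ell)$ agrees with $y$ on $\calB$, reproduces affine maps, and commutes with changes of labels. Its gradient is $C\eta$-close to a rotation. Therefore the local inverses $\chi:=\bar y^{-1}$ form a chart. Since the gradient of $F\bar y$ is $F\beta^{-1}$, \eqref{eqlocalrig} follows from \Hri\ applied to $Fy$. On balls of fixed radius centered at lattice points, the fields $D\bar y-F^{-1}$ belong to a finite-dimensional space. Equivalence of norms gives \eqref{eqinverse}.
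\end{proof}

We recall the geometric rigidity theorem \cite{FJM}. If $\Omega$ is a bounded connected Lipschitz set, then for every $f\in W^{1,2}(\Omega;\R^d)$ there is $Q\in\SO(d)$ with
\[
 \|Df-Q\|_{L^2(\Omega)}\le C\|\dist(Df,\SO(d))\|_{L^2(\Omega)}.
\]
The constant is invariant under dilations and uniform over uniformly bi-Lipschitz images of $\Omega$.

\begin{lemma}\label{lemannulus}
There are $s_0,C>0$ with the following property. Let $s\ge s_0$, let $X$ be ordered in $A_s^+$, and let $\Lambda:=E(X;A_s^+)\le s$. Then continuation around the axis changes $\chi$ by a translation $b\in\calB$, and there is $Q\in\SO(d)$ with $Q\tau=t$ such that
\begin{equation}\label{eqannulus}
 |b|^2+\int_{A_s'}[\beta-Q]^2dx\le C\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
We cover $T_{3s/5,7s}$ by four overlapping sectors and apply the rigidity theorem to a branch of $\chi$ in each. If $d=3$ we use $\lceil s/L\rceil$ periods and divide by their number, so that the constant does not depend on $s$. By \eqref{eqlocalrig} with $F=\Id$, the squared $L^2$ errors are at most $C\Lambda$. The rotations of consecutive sectors then differ by at most $C\Lambda^{1/2}/s$. After a full turn $\beta$ is multiplied by an element $P$ of the point group, and we obtain $|P-\Id|\le Cs^{-1/2}$. Hence $P=\Id$, and a single rotation $Q$ serves for all sectors. Integrating $\beta-Q$ along circles gives $|b|^2\le C\Lambda$. Integrating along periods gives $|t-Q\tau|\le C\Lambda^{1/2}/s$, so that we can adjust $Q$ to have $Q\tau=t$. Finally we use \eqref{eqinverse}.
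\end{proof}

We call $b$ the Burgers vector of $A_s^+$. Replacing $\chi$ by $Q^T\chi$ and $\calB$ by $Q^T\calB$, we can \emph{normalize} to $Q=\Id$ and $t=\tau$. The tensor $\C$ and the vector $b$ rotate with the lattice, and the numbers $\psi(b)$ and $\psirel(b)$ do not depend on the choice of $Q$ or of the branch. Up to rotations about the axis only finitely many lattices arise in this way, so that all constants are uniform.

\subsection{Lower bound for a cylinder}

We first expand the energy at a single scale.

\begin{lemma}\label{lemexp}
Let $s$ be large, and let $\chi=x+u_b+w$ be any chart for $X$ in $A_s^+$, with $w$ single-valued and $\tau$-periodic. Assume that
\[
 M:=1+|b|^2+\int_{A_s'}[\beta-\Id]^2dx\le s^{1/2}.
\]
Set $\theta_s:=\vartheta_{2s}-\vartheta_s$ and $\tilde E_x:=V((\Id+\xi_b(x))g(x))\ge0$. Then
\begin{equation}\label{eqexp}
 \sum_{x\in X}\theta_sE_x=\psi(b)\log2+\sum_{x\in X}\theta_s\tilde E_x+\int\theta_s\,\C\xi_b\cdot Dw\,dx+O\Big(\frac{M^{3/2}}s\Big),
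\end{equation}
and $\tilde E_x\le C[Dw]^2(x)+CMs^{-4}$ in $A_s$. For the chart of Lemma~\ref{lemchart}, and almost every $z\in A_s$,
\begin{equation}\label{eqrem}
 \dist^2(\beta-\xi_b,\SO(d))(z)\le C\sum_{x\in X\cap B_{R_1}(z)}\tilde E_x+\frac{CM}{s^2}[\beta-\Id]^2(z)+\frac{CM^2}{s^4}.
\end{equation}
\end{lemma}
\begin{proof}
We write $m:=[\beta-\Id]$, $\tilde g:=(\Id+\xi_b)g$ and $\nabla_\rho w(x):=w(x_\rho)-w(x)$. From $\chi(x_\rho)-\chi(x)=\rho$ we obtain
\begin{equation}\label{eqgtilde}
 \tilde g-\iota=-\nabla w+O(|b|s^{-2}),
\end{equation}
which gives the upper bound on $\tilde E_x$. We now expand $V(g)=V(\tilde g-\xi_bg)$ around $\tilde g$ and use
\[
 DV(\tilde g)=H[\tilde g-\iota,\cdot]+O(|\tilde g-\iota|^2),\qquad D^2V(\tilde g)=H+O(|\tilde g-\iota|).
\]
These two bounds are trivial where $\tilde g$ is not close to $\iota$. Since $|g-\iota|\le Cm$ and $|\xi_b|\le C|b|/s$, we obtain
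\begin{equation}\label{eqpointwise}
 E_x=\frac v2\C\xi_b\cdot\xi_b+\tilde E_x+H[\xi_b\iota,\nabla w]+O\Big(\frac{|b|}s\Big(m^2+\frac M{s^2}\Big)\Big).
\end{equation}
We multiply by $\theta_s$ and sum. The last term contributes $O(M^{3/2}/s)$. By \eqref{eqriemann}, the first one contributes $\psi(b)\log2+O(M^{3/2}/s)$.

The third term gives $\sum_\rho\sum_xS_\rho(x)\cdot\nabla_\rho w(x)$, where $S_\rho:=\theta_s(H\xi_b\iota)_\rho$ obeys $|D^kS_\rho|\le C|b|s^{-1-k}$ for $k\le2$. On a neighbourhood of $A_s$ we have $\|[Dw]\|_{L^2}^2\le CM$ and, after subtracting a constant from $w$, $\|[w]\|_{L^2}^2\le Cs^2M$. The map $x\mapsto x_\rho$ is a bijection with inverse $x\mapsto x_{-\rho}$, and
\[
 S_\rho(x_{-\rho})-S_\rho(x)=-DS_\rho(x)\rho+O(|b|s^{-2}m+|b|s^{-3}).
\]
We sum by parts, apply \eqref{eqriemann} to $f=(DS_\rho\,\rho)\cdot w$, and integrate by parts. The Cauchy--Schwarz inequality bounds each error by $CM^{3/2}/s$, so that
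\begin{align*}
 \sum_xS_\rho\cdot\nabla_\rho w&=-\sum_x(DS_\rho\,\rho)\cdot w+O(M^{3/2}/s)\\
 &=\frac1v\int S_\rho\cdot(Dw\,\rho)\,dx+O(M^{3/2}/s).
\end{align*}
Summing over $\rho$ and recalling \eqref{eqC} proves \eqref{eqexp}.

For \eqref{eqrem} we use \eqref{eqlocalrig} with $F=\Id+\xi_b(z)$. A nonnegative $C^2$ function obeys $V(g_1)\le2V(g_2)+C|g_1-g_2|^2$ locally, hence $V(Fg(x))\le2\tilde E_x+C|b|^2s^{-4}$. It remains to observe that $\beta F^{-1}=\beta-\xi_b+O(|\xi_b|m+|\xi_b|^2)$.
\end{proof}

The next statement is an atomistic version of \cite[Proposition~4.3]{CGM}, with a remainder term. The rotations at the various scales are compared as in \cite[Lemma~4.1]{CGM}.

\begin{proposition}\label{propneck}
Let $r$ be large and $R=2^nr$ with $n\ge4$. Assume that $X$ is ordered in $T_{r/2,4R}$ and that $\Lambda_s:=E(X;A_s^+)\le s^{1/4}$ for $s\in\{r,2r,\dots,R/2\}$. Let $b$ be the Burgers vector, and normalize in $A^+_{R/2}$. Then
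\begin{equation}\label{eqneck}
\begin{split}
 E(X;T_{r,2R})\ge{}&\psi(b)\log\frac Rr+\frac1C\int_{T_{4r,R/2}}\dist^2(\beta-\xi_b,\SO(d))\,dx\\
 &-C|b|\Big(\Lambda_{R/2}^{1/2}+\sum_{k=0}^{n-1}2^{-k}\Lambda_{2^kr}^{1/2}\Big)-C.
\end{split}
\end{equation}
\end{proposition}
\begin{proof}
The rotations $Q_s$ of Lemma~\ref{lemannulus} obey $|Q_s-Q_{2s}|\le C(\Lambda_s+\Lambda_{2s})^{1/2}/s$, and $Q_{R/2}=\Id$. Therefore
\begin{equation}\label{eqchain}
 |b|+\|[\beta-\Id]\|_{L^2(A_s')}\le C\sum_{k\ge0,\ 2^ks\le R/2}2^{-k}\Lambda_{2^ks}^{1/2}\le Cs^{1/8}.
\end{equation}
The function $w:=\chi-x-u_b$ is single-valued and periodic, and Lemma~\ref{lemexp} applies at each scale with $M\le Cs^{1/4}$. We sum \eqref{eqexp} over $s$. The weights add up to $\vartheta_R-\vartheta_r$, and the errors form a convergent geometric series. The linear term is estimated by Lemma~\ref{lemlinear} and \eqref{eqchain}, and the sum of the $\tilde E_x$ by \eqref{eqrem}.
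\end{proof}

\section{Upper bound}\label{secub}

We say that $X$ has a \emph{$\Lambda$-collar} at $(z,r)$ if $X$ is ordered in $A_r^+(z)$ and $E(X;A_r^+(z))\le\Lambda$. By Lemma~\ref{lemannulus}, for large $r$ a collar has a Burgers vector $b$, which ranges over a finite set depending on $\Lambda$.

\begin{lemma}\label{lemub}
For every $\Lambda>0$ there are $r_\Lambda$ and $C_\Lambda$ with the following property. If $r\ge r_\Lambda$ and $X$ has a $\Lambda$-collar at $(z,r)$ with Burgers vector $b$, then there is a configuration $X'$ which agrees with $X$ outside $T_{2r}(z)$ and obeys
\begin{equation}\label{equb}
 E(X';T_{4r}(z))\le\psirel(b)\log r+C_\Lambda .
\end{equation}
If $\Lambda$ is sufficiently small, then $b=0$, $r_\Lambda$ does not depend on $\Lambda$, and $C_\Lambda\le C\Lambda$.
\end{lemma}
\begin{proof}
We let $z=0$ and normalize. We fix an optimal splitting $b=b_1+\dots+b_N$ and distinct points $a_1,\dots,a_N\in\R^2$ with $|a_i|<\frac14$, and set
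\[
 u_0(x):=\sum_{i=1}^Nu_{b_i}(x-ra_i),\qquad w:=\chi-x-u_0 .
\]
The function $w$ is single-valued and periodic in $A_r^+$. By \eqref{eqannulus},
\[
 \int_{A_r'}[Dw]^2dx\le M:=C\Lambda+C\Big(\sum_i|b_i|\Big)^2 .
\]
Let $\bar w$ be its mean over $A_r'$. Since $Dw$ is bounded, also $\int_{A_r'}|Dw|^4\le CM$. The inequalities of Poincar\'e and Morrey, applied on $\lceil r/L\rceil$ periods if $d=3$, give
\begin{equation}\label{eqmorrey}
 \|[w-\bar w]\|_{L^2(A_r)}\le CrM^{1/2},\qquad\|w-\bar w\|_{L^\infty(A_r)}\le Cr^{1/2}M^{1/4}.
\end{equation}

We divide $T_{r,2r}$ into $n$ concentric layers of equal width and select one on which $\int[Dw]^2\le M/n$. If $n:=\lceil CM/\eta_0^2\rceil$ with $C$ large, then $|Dw|\le\eta_0/4$ in this layer, away from its boundary. Let $\theta$ be a cutoff which passes from $0$ to $1$ in the middle third of the layer, with $|D\theta|\le Cn/r$. We define
\[
 \chi':=x+u_0+\bar w+\theta(w-\bar w),
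\]
which equals $\chi$ outside the layer. By \eqref{eqmorrey}, for large $r$ its gradient is $\eta_0$-close to $\Id$ in the transition zone. The same holds further inside, if we remove the cylinders $T_{r_0}(ra_i)$ for a large constant $r_0$. Let $X'$ agree with $X$ outside $T_{2r}$. In $T_{2r}$ let it consist of the points outside these cylinders at which $\chi'\in\calB$. This is well defined because $b_i\in\calB$.

By \eqref{eqsite} and \eqref{eqmorrey}, the energy of $X'$ in $T_{4r}\setminus T_r$ is at most $Cn^2M$. The atoms within a bounded distance of the removed cylinders contribute a bounded amount. For the other atoms in $T_r$, at distance $\varrho$ from the nearest line $\{x'=ra_i\}$, a Taylor expansion gives
\[
 E_x=\frac v2\C Du_0\cdot Du_0+O(\varrho^{-3}).
\]
By \eqref{eqriemann} their energy is at most $\int\frac12\C Du_0\cdot Du_0\,dx+C$, where the integral extends over $T_{2r}$ without the cylinders. The mixed terms are bounded, and \eqref{eqpsi} yields \eqref{equb}.

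If $\Lambda$ is small, then \eqref{eqannulus} implies $b=0$. In this case $N=0$, $M=C\Lambda$, $n=1$, and $X'$ has no energy in $T_r$.
\end{proof}

\section{Compactness of the cores}\label{seccomp}

\subsection{Clearing out}

\begin{lemma}\label{lemclear}
There are $c_2,C>0$ such that the following holds. Let $z\in D(X)$, and let $X$ be $2$-minimal in $T_R(z)$. If $C\le r\le R/8$ and $A_r^+(z)$ does not meet $D(X)$, then $X$ is ordered in $A_r^+(z)$. Moreover,
\begin{equation}\label{eqclear}
 E(X;T_R(z))\ge c_2\log R-C .
\end{equation}
\end{lemma}
\begin{proof}
If $A_r^+(z)$ contained no atom, we could delete all atoms in $T_r(z)$. This would give $E(X;T_{2r}(z))=0$, in contradiction to $z\in D(X)$. The first assertion follows from Lemma~\ref{lemchart}.

Assume that $C\le r\le R/16$ and $E(X;T_{r/4,16r}(z))\le c_0$, where $c_0\le c_1$ is small. Then $A_r^+(z)$ does not meet $D(X)$, and $X$ has a $c_0$-collar at $(z,r)$. By Lemma~\ref{lemub} and minimality, $E(X;T_{4r}(z))\le Cc_0$. If $Cc_0\le c_1$, this contradicts $z\in D(X)$. Hence each of these annuli has energy larger than $c_0$, and we sum over disjoint ones.
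\end{proof}

\subsection{Descent through the scales}

We first pass from a radius $R$ to a radius below $\sqrt R$.

\begin{proposition}\label{propstep}
Let $b\in\calB$ and $\Psi:=\psirel(b)$. There is $\sigma\in(0,\frac18]$ with the following property. Let $R_j\to\infty$, let $X_j$ be configurations, and set $D_j:=D(X_j)\cap T_{2R_j}$. Assume that
\begin{enumerate}
\item[(a)] $D_j\subset T_{R_j}$, and $X_j$ is ordered in $T_{R_j,2R_j}$, with Burgers vector $b$ and $t=\tau$;
\item[(b)] $\limsup_j E(X_j;T_{2R_j})/\log R_j\le\Psi$;
\item[(c)] for each $\theta<1$ and all large $j$, $X_j$ is $2$-minimal in $T_{R_j^\theta}(z)$ for all $z\in D_j$.
\end{enumerate}
Then, along a subsequence, there are an optimal splitting $b=b_1+\d\relax\!\cdots+b_N$, points $z_j^i\in D_j$ and radii $r_j\in[R_j^\sigma,R_j^{1/2}]$ such that $D_j\subset\bigcup_iT_{r_j/2}(z_j^i)$ and $X_j$ has a $(3\Psi+3)$-collar with Burgers vector $b_i$ at $(z^i_j,r_j)$.
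\end{proposition}
\begin{proof}
There is $\gamma\in(0,1]$ such that every splitting of $b$ which is not optimal has $\sum_i\psi(b_i)\ge\Psi+\gamma$. We choose $\sigma$ with $8\sigma\Psi<\gamma$, and pass to subsequences without notice.

\medskip
\textit{Step 1: Clusters.} Let $\{p_j^k\}_k$ be a maximal $R_j^\sigma$-separated subset of $D_j\subset\R^2$. By (c) and \eqref{eqclear}, each of the disjoint cylinders $T_{R_j^\sigma/2}(p_j^k)$ has energy at least $c_2\sigma\log R_j-C$. By (b) the number of points is bounded, and we take it to be constant. We can also assume that the limits
\[
 \theta_{kl}:=\lim_{j\to\infty}\frac{\log|p_j^k-p_j^l|}{\log R_j}\in[\sigma,1],\qquad k\ne l,
\]
exist. They obey $\theta_{km}\le\max\{\theta_{kl},\theta_{lm}\}$. We choose finitely many disjoint compact intervals in $(\sigma,1)$, of total length at least $1-2\sigma$, which contain neither $\frac12$ nor any $\theta_{kl}$.

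Let $I=[\alpha,\alpha']$ be one of them. The condition that $k=l$ or $\theta_{kl}<\alpha$ is an equivalence relation. We select one point $z_j^i$ from each class and set
\[
 U_j^{I,i}:=T_{R_j^\alpha,R_j^{\alpha'}}(z_j^i).
\]
For large $j$ these hollow cylinders do not meet $D_j$, and $D_j\subset\bigcup_iT_{R_j^\alpha/2}(z_j^i)$. They are disjoint for different pairs $(I,i)$. The complement in $T_{2R_j}$ of the closed inner cylinders is connected, and by (a) $X_j$ is ordered there. By Lemma~\ref{lemannulus}, continuation around each hole changes $\chi$ by a translation $b^{I,i}$. Thus $\beta$ is single-valued in this set, and Stokes' theorem gives $\sum_ib^{I,i}=b$. By (b), each $U_j^{I,i}$ contains an annulus $A_s^+(z^i_j)$ of bounded energy. Hence the $b^{I,i}$ are bounded, and we take them independent of $j$.

\medskip
\textit{Step 2: Selection of an interval.} We can assume that
\[
 e_I:=\lim_{j\to\infty}\frac1{\log R_j}\sum_iE(X_j;U_j^{I,i})
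\]
exists. We apply Proposition~\ref{propneck} in each $U_j^{I,i}$. As $\Lambda_s\le C\log R_j$ and $s\ge R_j^\sigma$, its assumption holds, and the error terms are $O(\log^{1/2}R_j)$. Therefore
\begin{equation}\label{eqeI}
 e_I\ge|I|\sum_i\psi(b^{I,i})\ge|I|\,\Psi .
\end{equation}
On the other hand $\sum_Ie_I\le\Psi$ by (b), so that $\sum_I(e_I-|I|\Psi)\le2\sigma\Psi$. The intervals contained in $(\sigma,\frac12)$ have total length at least $\frac14$. One of them consequently obeys
\begin{equation}\label{eqgoodI}
 e_I\le(1+8\sigma)\Psi|I|<(\Psi+\gamma)|I| .
\end{equation}
We fix this $I$ and write $b_i:=b^{I,i}$. By \eqref{eqeI} and \eqref{eqgoodI}, the nonzero $b_i$ form an optimal splitting of $b$.

\medskip
\textit{Step 3: Selection of a radius.} We divide the $U_j^{I,i}$ into annuli whose radii have ratio $16$. Since $\log16<3$, by \eqref{eqgoodI} there is $r_j$, the same for all $i$, such that $A_{r_j}^+(z_j^i)\subset U_j^{I,i}$ and
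\[
 \sum_iE(X_j;A^+_{r_j}(z_j^i))\le3\Psi+3 .
\]
If some $b_i$ vanished, then (c) and Lemma~\ref{lemub} would bound $E(X_j;T_{4r_j}(z_j^i))$ independently of $j$. This contradicts \eqref{eqclear} and concludes the proof.
\end{proof}

The energy of the new collars is bounded in terms of $b$ alone. Therefore the step can be repeated any number of times without loss in the constants.

\begin{proposition}\label{propcore}
For every $\Lambda>0$ there are $\kappa\in(1,2]$, $r_*$ and $C$ with the following property. Let $r\ge r_*$, let $X$ be $\kappa$-minimal in $T_{8r}(z)$, and let it have a $\Lambda$-collar at $(z,r)$ with Burgers vector $b$. Then:
\begin{enumerate}
\item[(i)] $D(X)\cap T_r(z)$ is covered by at most $C$ cylinders of radius $r_*$, and by one if $b$ is strictly stable;
\item[(ii)] $E(X;T_s(p))\le C\log s$ for all $p\in D(X)\cap T_r(z)$ and $2\le s\le r$.
\end{enumerate}
\end{proposition}
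\begin{proof}
By Lemma~\ref{lemannulus} there is $K\ge\Lambda$ such that $3\psirel(b)+3\le K$ for the Burgers vectors of all large $\Lambda$-collars. We call a $K$-collar \emph{admissible} if its Burgers vector obeys this inequality. There are finitely many such vectors, and we let $\sigma$ be the smallest of their exponents in Proposition~\ref{propstep}.

We claim that, if $r_*$ is large and $\kappa$ is close to $1$, the following holds for every admissible collar at $(z,r)$ such that $r\ge r_*$ and $X$ is $\kappa$-minimal in $T_{8r}(z)$. There are admissible collars at $(z^i,r')$, with $z^i\in T_{r/2}(z)$ and $r^\sigma\le r'\le r^{1/2}$, whose Burgers vectors form an optimal splitting of the given one, and such that the $T_{r'/2}(z^i)$ cover $D(X)\cap T_r(z)$. If not, there is a sequence of counterexamples with $r_j\to\infty$ and $\kappa_j\to1$. After normalizing and passing to a subsequence, the lattice and the Burgers vector are fixed. By Lemma~\ref{lemub} and $\kappa_j$-minimality, Proposition~\ref{propstep} applies with $R_j=r_j$. The collars which it provides are admissible, because $\psirel(b_i)\le\psirel(b)$. This is a contradiction.

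Since $T_{8r'}(z^i)\subset T_{8r}(z)$, we can apply the claim again to each new collar. We continue until all radii are below $r_*$. At every stage the Burgers vectors form an optimal splitting of $b$. Their number is therefore at most $\psirel(b)/\min_{\calB\setminus\{0\}}\psi$, and it is one if $b$ is strictly stable. This proves (i).

For (ii), we follow a chain of collars $(z^{(k)},r^{(k)})$ with $p\in T_{r^{(k)}/2}(z^{(k)})$ and stop at the last one with $r^{(k)}\ge s$. Then $r^{(k)}\le\max\{s^{1/\sigma},r_*\}$ and $T_s(p)\subset T_{4r^{(k)}}(z^{(k)})$. All radii in the chain are at least $r_*^\sigma$, so that Lemma~\ref{lemub} applies if $r_*$ is large. It gives the assertion.
\end{proof}

\section{Proofs of the main results}\label{secproofs}

We begin with the renormalized energy.

\begin{proof}[Proof of Proposition~\ref{propren}]
Assume that a sequence of configurations has charts $x+u_b+w_R$ in $A_R^+$, with $R\to\infty$ and $\|[Dw_R]\|_{L^2(A_R')}\to0$. By \eqref{eqgtilde} and \eqref{eqpointwise}, the sum of $|E_x-\frac v2\C\xi_b\cdot\xi_b|$ over any $T_{aR,a'R}$ with $\frac23<a<a'<6$ tends to zero. With \eqref{eqriemann} we obtain
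\begin{equation}\label{eqweak}
 \sum_xE_x\,f(x'/R)\to\int f(x')\,\tfrac12\C\xi_b\cdot\xi_b\,dx
\end{equation}
for smooth $f$ supported in $\{\frac23<|x'|<6\}$. As the limit is absolutely continuous, \eqref{eqweak} extends to piecewise continuous $f$.

Let $X\in\calA_b$. Then $\sum_x\tilde E_x$ converges at infinity by Lemma~\ref{lemexp}. Summing \eqref{eqexp} and using Lemma~\ref{lemlinear}, we see that $\sum_x\vartheta_{2^n}E_x-\psi(b)\log2^n$ is a Cauchy sequence. By \eqref{eqweak} we can replace the smooth cutoffs by sharp ones at arbitrary radii. Hence $\calE(X)$ exists.

The class $\calA_b$ is invariant under compact perturbations, so minimizers of $\calE$ are ground states. Conversely, let $X\in\calA_b$ be a ground state and $X'\in\calA_b$. We rotate both to the form \eqref{eqAb}, with correctors $w$ and $w'$. For large $R$ we choose a bounded $a\in\R^d$ such that the mean of $a+w'-w$ over $A_R'$ is a lattice vector $\ell$. The configuration $X'-a$ has the corrector
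\[
 w_a(x):=a-\ell+w'(x+a)+u_b(x+a)-u_b(x).
\]
The mean of $w_a-w$ over $A_R'$ tends to zero as $R\to\infty$, and so does $\|[Dw_a]\|_{L^2(A_R')}$. By Poincar\'e's inequality, $w'':=w+\vartheta_R(w_a-w)$ obeys $\|[Dw'']\|_{L^2(A_R')}\to0$. It therefore defines a configuration $X''$ which equals $X'-a$ in $T_R$ and $X$ outside $T_{2R}$. By minimality and \eqref{eqweak},
\[
 E(X;T_{3R})\le E(X'';T_{3R})=E(X';T_{3R})+o(1).
\]
This shows that $\calE(X)\le\calE(X')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmreg}]
We take $c_1\le\eps$, so that the atoms in question lie in $D(X)$. It suffices to show that $D(X)\cap T_{R/2}$ is covered by a bounded number of cylinders of bounded radius, and we can assume that $R$ is large.

Let $P$ be a maximal $R^{1/4}$-separated subset of $D(X)\cap T_{3R/4}$. By \eqref{eqclear} it has at most $n=n(K)$ points. Fix $p\in P\cap T_{2R/3}$ and divide $[\frac13,\frac12]$ into $2n+1$ equal intervals $[\alpha,\alpha']$. Each $T_{R^{1/4}}(p')$, $p'\in P$, meets at most two of the sets $T_{R^\alpha,R^{\alpha'}}(p)$. One of them is therefore disjoint from $D(X)$, and by Lemma~\ref{lemclear} $X$ is ordered in it. It contains at least $c(K)\log R$ disjoint annuli $A_r^+(p)$. Hence $X$ has a $\Lambda(K)$-collar at $(p,r)$ for some $r\in[R^{1/3},R^{1/2}]$. We conclude with Proposition~\ref{propcore}(i).
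\end{proof}

The next lemma identifies the far field of a ground state with a bounded core.

\begin{lemma}\label{lemfar}
Let $X$ be a ground state which is ordered outside some cylinder, with Burgers vector $b$ and $t=\tau$. If $E(X;T_s)\le C\log s$ for all $s\ge2$, then $\psi(b)=\psirel(b)$ and $X\in\calA_b$.
\end{lemma}
\begin{proof}
We fix a large $r$. By the energy bound there are radii $R_j=2^{n_j}r\to\infty$ such that $X$ has collars of bounded energy at $(0,R_j/2)$. Let $Q_j$ be their rotations. After passing to a subsequence and rotating $X$, we have $Q_j\to\Id$. Proposition~\ref{propneck} applies, with error terms bounded independently of $j$. We combine it with Lemma~\ref{lemub} and undo the normalization, setting $\xi^j(x):=\xi_b(Q_jx)Q_j$. This gives
\[
 \psi(b)\log R_j+\frac1C\int_{T_{4r,R_j/2}}\dist^2(\beta-\xi^j,\SO(d))\,dx\le\psirel(b)\log R_j+C .
\]
Hence $\psi(b)=\psirel(b)$ and, by Fatou's lemma, $\dist(\beta-\xi_b,\SO(d))$ is square integrable outside $T_{4r}$.

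The field $\beta-\xi_b$ is the gradient of $x+w$, where $w:=\chi-x-u_b$ is single-valued and periodic. Rigidity in $A_{2^kr}$, applied as in Lemma~\ref{lemannulus}, gives rotations $P_k$ such that the numbers $\eps_k:=\|\beta-\xi_b-P_k\|_{L^2(A_{2^kr})}$ are square summable. Since $2^k|P_k-P_{k+1}|\le C(\eps_k+\eps_{k+1})$, the $P_k$ converge to some $P$, and
\[
 2^k|P_k-P|\le C\sum_{m\ge k}2^{k-m}\eps_m
\]
is square summable as well. Thus $\beta-\xi_b-P\in L^2$ near infinity. Comparison with the collars shows that $|P-Q_j|\le C/R_j$, so that $P=\Id$. Finally, \eqref{eqinverse} with $F=\Id+\xi_b(z)$ and $|D\xi_b|\le C|x'|^{-2}$ imply that $[Dw]\in L^2$ near infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmclass}]
Let $R_j\to\infty$ be such that $E(X;T_{R_j})\le K\log R_j$. By the proof of Theorem~\ref{thmreg}, $D(X)\cap T_{R_j/2}$ is covered by a bounded number of cylinders of bounded radius. Hence $D(X)$ is bounded.

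Assume first that $D(X)$ is empty. Then $X$ is ordered everywhere, and all Burgers vectors vanish. There are collars of bounded energy at arbitrarily large radii, so by Lemma~\ref{lemub} the total energy is finite. Then $E(X;A_r^+)\to0$ as $r\to\infty$, and the last part of Lemma~\ref{lemub} shows that the total energy is zero. By \Hcr, $X$ is a perfect crystal.

Otherwise we can assume $0\in D(X)$. By Lemma~\ref{lemclear}, $X$ is ordered outside some cylinder. Again there are collars of bounded energy at arbitrarily large radii. Their Burgers vector $b$ is not zero, by Lemma~\ref{lemub} and \eqref{eqclear}. Proposition~\ref{propcore}(ii) gives $E(X;T_s)\le C\log s$ for all $s\ge2$. We rotate the lattice so that $t=\tau$ and apply Lemma~\ref{lemfar}.
\end{proof}

We finally prove existence. We minimize in large cylinders, and use a slowly varying weight to keep the defects away from the boundary.

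\begin{proof}[Proof of Theorem~\ref{thmexist}]
(ii): Let $X\in\calA_b$. By \eqref{eqsite}, $X$ has collars of bounded energy at $(0,r)$ for all large $r$, with Burgers vector $b$. The configuration $X'$ of Lemma~\ref{lemub} belongs to $\calA_b$, and
\[
 \calE(X')=\calE(X)+E(X';T_{4r})-E(X;T_{4r})\le(\psirel(b)-\psi(b))\log r+C .
\]
This tends to $-\infty$ as $r\to\infty$. By Proposition~\ref{propren} there is no ground state in $\calA_b$.

\medskip
(i), \textit{Step 1: A weighted problem.} Let $R$ be large, $\lambda:=\log R$ and $K:=2\psi(b)/c_1$. We define a weight $\omega$, depending on $|x'|$, by
\[
 \omega:=1\ \text{ for }|x'|\le R-\frac{4R}\lambda,\qquad\omega:=K\lambda\ \text{ for }|x'|\ge R-\frac{2R}\lambda,
\]
with $\log\omega$ affine in $|x'|$ in between. With $X_b$ as in \eqref{eqXb}, we minimize
\[
 F_R(X):=\sum_{x\in X\cap T_{R+2R_0}}\omega(x)E_x(X)
\]
over the configurations which contain $X_b\setminus T_R$ and obey $X\setminus X_b\subset\overline{T_R}$. This set is compact and $F_R$ is lower semicontinuous, so there is a minimizer $X^R$. Since $E_x(X_b)\le C|x'|^{-2}$, the energy of $X_b$ in the part of $T_{R+2R_0}$ where $\omega\ne1$ is $O(1/\lambda)$. With Proposition~\ref{propren} we obtain
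\begin{equation}\label{eqFR}
 F_R(X^R)\le F_R(X_b)\le\psi(b)\log R+C .
\end{equation}
If $|z|\ge R-R/\lambda$, then \eqref{eqFR} implies $E(X^R;T_{R_2}(z))\le\psi(b)/K+o(1)<c_1$. Hence $D(X^R)\subset T_{R-R/\lambda}$. Outside this cylinder $X^R$ is ordered, and it has the same Burgers vector and the same vector $t$ as $X_b$.

Fix $\theta<1$. For $z\in D(X^R)$ and large $R$, the cylinder $T_{R^\theta}(z)$ is contained in $T_R$, and the oscillation of $\log\omega$ in it is at most $CR^{\theta-1}\lambda\log\lambda$. Therefore $X^R$ is $\kappa_R$-minimal in $T_{R^\theta}(z)$, with $\kappa_R\to1$.

\medskip
\textit{Step 2: The core is bounded.} By Step 1 and $\psi(b)=\psirel(b)$, Proposition~\ref{propstep} applies along a sequence $R_j\to\infty$. As $b$ is strictly stable, it provides a single collar at $(z_j,r_j)$, which surrounds all the defects, with $z_j\in D(X^{R_j})$ and $R_j^\sigma\le r_j\le R_j^{1/2}$. We set $X_j:=X^{R_j}-z_j$. This configuration is $\kappa_j$-minimal in $T_{8r_j}$, with $\kappa_j\to1$. Proposition~\ref{propcore} gives
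\[
 D(X_j)\subset T_{2r_*},\qquad E(X_j;T_s)\le C\log s\quad\text{for }2\le s\le r_j,
\]
with constants independent of $j$.

\medskip
\textit{Step 3: The limit.} A subsequence of $X_j$ converges locally to a configuration $X$. By lower semicontinuity, $D(X)\subset T_{2r_*}$ and $E(X;T_s)\le C\log s$ for $s\ge2$. Every point outside $T_{3r_*}$ has an atom within a bounded distance, so $X$ is ordered there. On a fixed annulus, for large $j$, the labels of $X_j$ are also labels of $X$. Hence $X$ has Burgers vector $b$, and $t=\tau$.

It remains to show that $X$ is a ground state. Let $X'$ be a compact perturbation of $X$, and let $S$ be so large that $X'=X$ and $X$ is ordered outside $T_{S/2}$. For $x\in X\cap T_S$ let $x_j$ be the nearest atom of $X_j$, and set
\[
 X_j':=(X'\cap T_S)\cup\big(X_j\setminus\{x_j:x\in X\cap T_S\}\big).
\]
Near $\partial T_S$ the distances between atoms of $X$ are strictly larger than $\delta$, so that $X_j'$ is a configuration for large $j$. We choose $S'>S+2R_0$ with $X\cap\partial T_{S'}=\emptyset$. In $T_{S-2R_0}$ the site energies of $X'_j$ and $X'$ coincide. In the rest of $T_{S'}$ they converge, since $V$ is continuous. Therefore
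\[
 E(X;T_{S'})\le\liminf_{j\to\infty}E(X_j;T_{S'})\le\liminf_{j\to\infty}\kappa_jE(X_j';T_{S'})=E(X';T_{S'}).
\]
Thus $X$ is a ground state. By Lemma~\ref{lemfar} it belongs to $\calA_b$, and by Proposition~\ref{propren} it minimizes $\calE$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ADGP} R.~Alicandro, L.~De Luca, A.~Garroni, and M.~Ponsiglione. Metastability and dynamics of discrete topological singularities in two dimensions: a $\Gamma$-convergence approach. \emph{Arch. Ration. Mech. Anal.} 214 (2014).

\bibitem{ADLPP} R.~Alicandro, L.~De Luca, G.~Lazzaroni, M.~Palombaro, and M.~Ponsiglione. Coarse-graining of a discrete model for edge dislocations in the regular triangular lattice. \emph{J. Nonlinear Sci.} 33 (2023).

\bibitem{ADPP} R.~Alicandro, L.~De Luca, M.~Palombaro, and M.~Ponsiglione. $\Gamma$-convergence analysis of the nonlinear self-energy induced by edge dislocations in semi-discrete and discrete models in two dimensions. \emph{Adv. Calc. Var.} 18 (2025).

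\bibitem{BBH} F.~Bethuel, H.~Brezis, and F.~H\'elein. \emph{Ginzburg--Landau vortices}. Birkh\"auser, 1994.

\bibitem{BHO} J.~Braun, T.~Hudson, and C.~Ortner. Asymptotic expansion of the elastic far-field of a crystalline defect. \emph{Arch. Ration. Mech. Anal.} 245 (2022).

\bibitem{BMR} H.~Brezis, F.~Merle, and T.~Rivi\`ere. Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$. \emph{Arch. Ration. Mech. Anal.} 126 (1994).

\bibitem{CGM} S.~Conti, A.~Garroni, and R.~Marziani. Line-tension limits for line singularities and application to the mixed-growth case. arXiv:2207.01526, 2022.

\bibitem{CGO15} S.~Conti, A.~Garroni, and M.~Ortiz. The line-tension approximation as the dilute limit of linear-elastic dislocations. \emph{Arch. Ration. Mech. Anal.} 218 (2015).

\bibitem{CGO24} S.~Conti, A.~Garroni, and M.~Ortiz. A discrete crystal model in three dimensions: the line-tension limit for dislocations. arXiv:2407.15400, 2024.

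\bibitem{DGP} L.~De Luca, A.~Garroni, and M.~Ponsiglione. $\Gamma$-convergence analysis of systems of edge dislocations: the self energy regime. \emph{Arch. Ration. Mech. Anal.} 206 (2012).

\bibitem{EOS} V.~Ehrlacher, C.~Ortner, and A.~V. Shapeev. Analysis of boundary conditions for crystal defect atomistic simulations. \emph{Arch. Ration. Mech. Anal.} 222 (2016).

\bibitem{FT} L.~Flatley and F.~Theil. Face-centered cubic crystallization of atomistic configurations. \emph{Arch. Ration. Mech. Anal.} 218 (2015).

\bibitem{FJM} G.~Friesecke, R.~D. James, and S.~M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem{GLP} A.~Garroni, G.~Leoni, and M.~Ponsiglione. Gradient theory for plasticity via homogenization of discrete dislocations. \emph{J. Eur. Math. Soc.} 12 (2010).

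\bibitem{Hales} T.~C. Hales. A proof of Fejes T\'oth's conjecture on sphere packings with kissing number twelve. arXiv:1209.6043, 2012.

\bibitem{HO14} T.~Hudson and C.~Ortner. Existence and stability of a screw dislocation under anti-plane deformation. \emph{Arch. Ration. Mech. Anal.} 213 (2014).

\bibitem{HO15} T.~Hudson and C.~Ortner. Analysis of stable screw dislocation configurations in an antiplane lattice model. \emph{SIAM J. Math. Anal.} 47 (2015).

\bibitem{HB} D.~Hull and D.~J. Bacon. \emph{Introduction to dislocations}. 5th edition, Elsevier, 2011.

\bibitem{KZ} L.~Kreutz and T.~Ziereis. Emergence of rigid polycrystals from atomistic systems with general interactions. arXiv:2604.19239, 2026.

\bibitem{LM} S.~Luckhaus and L.~Mugnai. On a mesoscopic many-body Hamiltonian describing elastic shears and dislocations. \emph{Contin. Mech. Thermodyn.} 22 (2010).

\bibitem{Radin} C.~Radin. The ground state for soft disks. \emph{J. Stat. Phys.} 26 (1981).

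\bibitem{Sandier} E.~Sandier. Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\R^2$. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 128 (1998).

\bibitem{Shafrir} I.~Shafrir. Remarks on solutions of $-\Delta u=(1-|u|^2)u$ in $\R^2$. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 318 (1994).

\bibitem{Theil} F.~Theil. A proof of crystallization in two dimensions. \emph{Comm. Math. Phys.} 262 (2006).

\end{thebibliography}

\end{document}
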